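# Exact decay rate of large currents in supercritical random resistor networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of bond-diluted resistor networks have suggested that the large current tail above percolation threshold is exponential, and that the largest current grows like the logarithm of the system size $L$. We determine both laws rigorously, including their constants, in every dimension $d\ge3$ and at every bond density $p_c<p<1$. In three dimensions and at unit field we prove that: 1. the fraction of bonds with current above $t$ is $\exp\{-(\kappa+o(1))t^{3/2}\}$; 2. the rate $\kappa$ is an explicit function of the bulk conductivity, the percolation surface tension and the lattice Green function; and 3. the largest current in the bulk is asymptotic to $(3\ln L/\kappa)^{2/3}$. The rate is attained by a long insulated tube whose current passes through a single bond.

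## 1. Introduction

A conducting composite begins to fail where its current is largest, so the upper tail of the current distribution limits the load that it can carry. Shi, Wang, Forest and Mucha [18] simulated this distribution for bond percolation in an $L\times L\times L$ cube. At unit field they found a size-independent law with an exponential tail, whose rate was insensitive to the bond density near threshold. From it they derived a largest current of order $\ln L$.

Earlier predictions come from guessing the most dangerous defect. Duxbury, Leath and Beale [8] and Li and Duxbury [11] considered cracks, including cracks bridged by one bond. Machta and Guyer [13] and Chan, Machta and Guyer [6] considered funnels. These heuristic arguments give various powers of $\ln L$; see the review [17]. On the rigorous side, Armstrong and Dario [2] and Dario [7] bound the tail by $C\exp(-ct^s)$ with a small unspecified $s>0$. Bou-Rabee, Cooperman and Dario [4] prove that the currents are unbounded.

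Here we find the exact logarithmic asymptotics of the tail. In three dimensions it is lighter than every exponential, so the law observed in [18] cannot persist to arbitrarily large currents. The main work lies in the constant. One must show that no defect, however branched or leaky, is more likely to produce a given current than the best straight tube.

## 2. Model and Method

Fix $d\ge3$ and $p\in(p_c,1)$. Each edge $b$ of $\mathbb Z^d$ is independently open, with conductance $a(b)=1$, with probability $p$. Otherwise it is closed and $a(b)=0$. We write $\nabla u$ for the forward differences of $u$, and call $u$ *harmonic* where $a\nabla u$ obeys Kirchhoff's node law. Its *energy* is $\sum a|\nabla u|^2$. Distances and balls $B_r(x)$ refer to the sup norm, and $\partial_aS$ is the set of open edges leaving $S$. Positive constants $c,C$ may change from line to line.

We use three networks, all at unit field.

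- In the *plate network* of [18], on $\{0,\dots,L\}^d$, the potential is $0$ on $x_1=0$ and $L$ on $x_1=L$.
- In the *periodic network*, $a$ is sampled on the torus of side $L$, and $u$ is harmonic with $u-x_1$ periodic. The current is $I_L=a\nabla u$.
- On the infinite cluster $\mathcal C_\infty$, let $\ell_\xi=\xi\cdot x+\chi_\xi$ be the harmonic function with sublinear $\chi_\xi$. Its gradient is stationary and linear in $\xi$. The current is $I=a\nabla\ell_{e_1}$, extended by zero off $\mathcal C_\infty$.

Let $\mu$ be the law of $|I(b)|$, averaged over the $d$ orientations of $b$. We rely on five known facts.

**(F1) Connectivity** [1, 16]. Call $x$ *$j$-regular* if the configuration in $B_{3j}(x)$ has exactly one cluster of diameter at least $j$, and this cluster meets every lattice translate of $[0,j)^d$ in that ball. This fails with probability at most $Ce^{-cj}$.

**(F2) Regularity** [2, Theorem 2(iii) and the gradient bound following it]. Let $\|\cdot\|_r$ be the root mean square over $\mathcal C_\infty\cap B_r$. There is a random $X$, with $\mathbb P(X>r)\le Ce^{-r^c}$, such that the following holds. If $u$ is harmonic on $\mathcal C_\infty\cap B_R$ and $X\le r\le R/2$, then for some $\xi$ and some constant $u_0$,
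$$\|u-u_0-\ell_\xi\|_r\le C(r/R)^2\|u\|_R,\qquad \|a\nabla u\|_r\le C\|a\nabla u\|_R .$$

**(F3) Corrector and flux** [7, Theorem 1], [10, Proposition 1.1]. For $|\xi|=1$, uniformly in $x,y,k$, each of
$$|\chi_\xi(x)-\chi_\xi(y)|\mathbf 1_{\{x,y\in\mathcal C_\infty\}},\qquad k^{d/2}\Big|k^{-d}\sum_{\mathcal C_\infty\cap[0,k)^d}a\nabla\ell_\xi-\sigma\xi\Big|$$
exceeds $s$ with probability at most $Ce^{-s^c}$. Here $\sigma=\sigma(p)\in(0,1]$ is the bulk conductivity.

**(F4) Conductivity** [2, 9]. One has $\sigma=\mathbb E\sum_iI(0,e_i)^2$. The least energy in a cube of side $n$ with boundary values $x_1$ has mean $(\sigma+o(1))n^d$. The energy of the plate network is $(\sigma+o(1))L^d$ in probability.

**(F5) Surface tension** [5]. Let $D$ be a cube of side $n$ with two faces normal to a unit vector $\nu$. Its mid-plane normal to $\nu$ divides its boundary vertices into two halves. Let $\mathrm{Sep}(D)$ be the event that no open path in $D$ joins the halves. Then
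$$-n^{1-d}\ln\mathbb P(\mathrm{Sep}(D))\to\tau(\nu),$$
uniformly in the position of $D$, and $\tau$ extends to a norm with the symmetries of the lattice. (In [5] the separating surface is pinned to the rim of the mid-section. Closing $O(n^{d-2})$ edges along the rim accounts for this and for the position of $D$.)

We write $\mathrm{Per}(F)=\int_{\partial^*F}\tau(\nu)$ for the weighted perimeter and $\mathrm{Per}(F;Q)$ for its part in $Q$. Standard facts on sets of finite perimeter are in [14]. Let $w$ be the least weighted perimeter, within the hyperplane $e_1^\perp$, of a set of unit $(d-1)$-dimensional volume. Let $G$ be the decaying solution of $\sum_{y\sim x}(G(x)-G(y))=\mathbf 1_{\{x=0\}}$ on $\mathbb Z^d$. Put
$$q=\frac{d-2}{d-1},\qquad \beta=1+q,\qquad \rho=1+2G(0)+2G(e_1)=1-\frac1d+4G(0).$$

Our method is to repair an exceptional network by resampling a few edges, and to show that the potential then changes appreciably only on a small, almost insulated set. We follow the current from the hot edge until it leaves this set. Comparing its dissipation with the available voltage bounds the area of the insulating walls from below.

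## 3. Results and Discussions

**Theorem 1.** *For $d\ge3$ and $p_c<p<1$,*
$$\lim_{t\to\infty}\frac{-\ln\mu([t,\infty))}{t^\beta}=\kappa:=\frac{\beta^\beta}{q^q}\,\frac{\rho\,w}{\sigma^q}.$$

For $d=3$ we have $\beta=3/2$, and Watson's value $G(0)=0.25273\ldots$ gives
$$\kappa=\frac{3\sqrt3}{2}\Big(\frac23+4G(0)\Big)\frac{w}{\sqrt\sigma}\approx4.36\,\frac{w(p)}{\sqrt{\sigma(p)}}.$$

**Theorem 2.** *Under the same assumptions, the following limits hold in probability as $L\to\infty$.*

*(a) The empirical distribution of the absolute currents in the plate network converges weakly to $\mu$.*

*(b) The largest current in the periodic network is $(1+o(1))(d\ln L/\kappa)^{1/\beta}$. So is the largest current in the central cube $[L/4,3L/4]^d$ of the plate network.*

Thus $\mu$ is the limiting distribution studied in [18]. Discarding zero currents, as is done there, changes the tail by a bounded factor.

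The constant has a simple heuristic reading. An insulated tube of length $\ell$ and cross-section $A$ has voltage $\ell$ across it. With a one-bond constriction, its resistance is $\rho+\ell/(\sigma A)$. Its wall has probability about $\exp(-wA^q\ell)$. At current $t$ the cheapest choice is $\ell=\beta\rho t$ and $A=\beta t/(q\sigma)$, and the cost is $\kappa t^\beta$. We now give the proofs.

### 3.1. Mesoscale Current Response

Let $j$ be a large integer, and put $k=j^3$ and $K=j^{3d+12}$. Call a vertex *large* if its cluster has diameter at least $j$, and call the other clusters *small*. Let $x^*$ be the large vertex nearest to $x$, with ties broken in a translation covariant way, and set $\tilde u(x)=u(x^*)$.

In a region of $j$-regular vertices, large vertices have density at least $cj^{-d}$. For neighbors $x,y$ in such a region, $x^*$ and $y^*$ are joined within $B_{3j}(x)$. Hence
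$$|\nabla\tilde u(x)|^2\le Cj^d\sum_{B_{3j}(x)}a|\nabla u|^2.\tag{1}$$

Let $E(x)$ and $J(x)$ be the averages of $\nabla\tilde u$ and $a\nabla u$ over $x+[0,k)^d$. Let $\Lambda(x)$ be the root mean square of $a\nabla u$ over $B_K(x)$. Call $x$ *good* if all of $B_K(x)$ is $j$-regular and every $u$ harmonic on $B_K(x)$ satisfies, at $x$,
$$|J-\sigma E|\le j^{-1}|E|+j^{-4}\Lambda,\qquad |a\nabla u|\le j|E|+j^{-4}\Lambda.\tag{2}$$
This property depends only on the edges in $B_{2K}(x)$.

**Lemma 1.** *A vertex is good with probability at least $1-Ce^{-j^c}$.*

*Proof.* Take $x=0$. By (F1)–(F3), the following all hold with the stated probability:

- $B_K$ is $j$-regular and meets $\mathcal C_\infty$, and $X\le k$;
- each $\chi_\xi$ oscillates by at most $j^{1/4}|\xi|$ on $\mathcal C_\infty\cap B_{2k}$;
- the flux average in (F3) is within $j^{-2}|\xi|$ of $\sigma\xi$.

The large vertices of $B_K$ are then those of $\mathcal C_\infty$. By (1) and the lattice Poincaré inequality, $\|u-\mathrm{const}\|_{K/2}\le CKj^{3d/2}\Lambda$. Apply (F2) with $r=2k$, and pass to the maximum at the price of a factor $Ck^{d/2}$. This gives
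$$|u-u_0-\ell_\xi|\le Cj^{-6}\Lambda\quad\text{on }\mathcal C_\infty\cap B_{2k}.\tag{3}$$
Small clusters carry no current, and the sum defining $E$ telescopes. Therefore
$$|E-\xi|+|J-\sigma\xi|\le Cj^{-2}|\xi|+Cj^{-6}\Lambda.\tag{4}$$
Also $|a\nabla u(0)|\le Cj^{1/4}|\xi|+Cj^{-6}\Lambda$. Eliminating $\xi$ gives (2). ∎

### 3.2. Finite Size Analysis

Call a periodic configuration good if all its vertices are good. We assume $L\ge10K$ and $\ln L\le j^{1/3}$.

**Lemma 2.** *(a) In a good periodic configuration, the potential can be chosen so that*
$$|u(x)-u(y)-(x_1-y_1)|\le j^{-1/2}|x-y|_1+K\qquad(x,y\in\mathbb Z^d).\tag{5}$$

*(b) Periodize the cube of side $L$ centered at an edge $b$ of the infinite network. Then $|I_L(b)-I(b)|\le1$ with probability at least $1-Ce^{-L^c}$.*

*Proof.* (a) Let $\Gamma$ be the orthogonal projection onto gradients of periodic functions. Its kernel consists of second differences of the torus Green function, which are $O((1+|x|)^{-d})$. So $\Gamma$ has norm at most $C\ln L$ on $\ell^\infty$.

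The field $E-e_1$ is such a gradient and $J$ is divergence free. Hence $\sigma(E-e_1)=\Gamma(\sigma E-J)$. By (2), $\max\Lambda\le\max|a\nabla u|\le2j\max|E|$, and then $|J-\sigma E|\le2j^{-1}\max|E|$. It follows that
$$|E-e_1|\le j^{-1/2},\qquad |a\nabla u|\le4j.\tag{6}$$
On each small cluster let $u$ be the value of $\tilde u$ at one of its vertices, chosen periodically. By (1), $u(x)$ is within $K/2$ of the average of $\tilde u$ over $x+[0,k)^d$. That average has gradient $E$, which proves (5).

(b) Take $j$ to be a small power of $L$. With the stated probability the torus is good, and the event in the proof of Lemma 1 holds at $b$. Then (3) applies to the periodic potential, and (4) and (6) give $|\xi-e_1|\le Cj^{-1/2}$. Thus $|I_L(b)-I(b)|\le Cj^{-1/4}$. ∎

### 3.3. Robustness of the Potential under Bond Changes

The next lemma uses the level set method of Stampacchia [19].

**Lemma 3.** *Let $a'$ be a good periodic configuration, with potential $u'$ satisfying (5). Let $a$ differ from $a'$ on at most $m\ge1$ edges of the torus. Put $V=(Km)^{d/(d-1)}$ and $H=CK^3m^{1/(d-1)}$. There are a potential $u$ for $a$ and a periodic function $v$ such that, on the torus,*
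$$|u-u'-v|\le H,\qquad |\operatorname{supp}v|\le2V,\qquad \sum a|\nabla v|^2\le CK^2V.$$

*Proof.* Let $\varphi=u-u'$, and let tildes refer to $a'$. Take $\varphi=0$ on the small $a'$-clusters that touch no changed edge. The other small clusters contain at most $Cmj^d$ vertices. Choose the remaining additive constant so that $\tilde\varphi$ has median zero.

For $s\ge0$ let $S_s=\{\varphi>s\}$. If $|S_s|\ge V$, then $\{\tilde\varphi>s\}$ has between $|S_s|/2$ and $L^d/2$ vertices. By isoperimetry it has at least $c|S_s|^{1-1/d}$ boundary edges. Within distance $3j$ of each there is an $a'$-open edge leaving $S_s$. Hence
$$|\partial_aS_s|\ge cj^{-d}|S_s|^{1-1/d}-m\ge K^{-1}|S_s|^{1-1/d}.\tag{7}$$

Let $\psi=\min((\varphi-s)_+,\delta)$. Both potentials are harmonic and $|\nabla u'|\le2K$, so
$$\sum a|\nabla\psi|^2\le\sum a\nabla\varphi\,\nabla\psi=\sum(a'-a)\nabla u'\,\nabla\psi\le2Km\delta.$$
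By the coarea formula and Cauchy–Schwarz,
$$\int_s^{s+\delta}|\partial_aS_{s'}|\,ds'\le(CKm\delta|S_s|)^{1/2}.\tag{8}$$

Let $s_i=\inf\{s\ge0:|S_s|\le2^iV\}$, which is zero for large $i$. Applying (7) and (8) on $[s_{i+1},s_i]$ gives
$$s_i-s_{i+1}\le CK^3m(2^iV)^{2/d-1}.$$
These bounds are summable because $d\ge3$, and they give $s_0\le H$. The same holds for $-\varphi$.

Thus $v=\operatorname{sign}(\varphi)(|\varphi|-H)_+$ has the first two properties. The third follows by Cauchy–Schwarz from
$$\sum a|\nabla v|^2\le\sum a\nabla\varphi\,\nabla v=-\sum a\nabla u'\,\nabla v.\qquad∎$$

In the next two subsections we take $L=\lceil t^{C_0}\rceil$, with $C_0\ge4$ so large that Lemma 2(b) fails with probability at most $e^{-t^2}$. Since $\beta<2$, it suffices to estimate the tail of $I_L$.

We take $j=\lceil t^\gamma\rceil$ with $\gamma>0$ sufficiently small. We write $Y\lesssim Z$ if $Y\le t^{C\gamma}Z$ for large $t$, where $C$ depends only on $d$. Since $\beta/(d-1)=1-q^2$,
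$$m\lesssim t^\beta\quad\text{implies}\quad H\lesssim t^{1-q^2},\qquad V\lesssim t^{\beta+1-q^2}\le t^{9/4}.\tag{9}$$
An event is *negligible* if its probability is $O(e^{-Mt^\beta})$ for every $M$.

### 3.4. Upper Bound on the Large Current Tail

Divide space into *cells* $z+[0,l)^d$, $z\in l\mathbb Z^d$, where $l=\lceil\ln^2t\rceil$. Assign the edge $(x,x+e_i)$ to the cell of $x$. Let $U(S)$ be the union of the cells that meet $S$. The following estimate is proved in the Appendix.

**Proposition 4.** *Fix $\alpha,c_0>0$. Outside an event of probability $\exp\{-(\alpha-o(1))t^\beta\}$ or less, the following holds. For every $S$ that is connected by open edges, with $0\in S\subset B_{t^3}$ and $|\partial_aS|\le t^{\beta-c_0}$, there is $F\subset\mathbb R^d$ with*
$$\mathrm{Per}(F)\le\alpha t^\beta,\qquad |F\triangle U(S)|\le\alpha t^{2-(1-q)/2}.$$

Fix $\sigma'>\sigma$ and $\alpha<\kappa(\sigma/\sigma')^q$, and let $b$ be an edge at the origin. We show that for large $t$, the inequality $|I_L(b)|\ge t$ is impossible outside negligible events and the exceptional event of Proposition 4.

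**Step 1: repairing the network.** We use the resampling scheme of Moser and Tardos [15]. While some vertex $x$ is not good, resample the edges in $B_{2K}(x)$.

Think of each edge as having a stack of independent values. For a prescribed sequence of $n$ vertices, the $n$ steps inspect disjoint sets of these values. So the procedure lasts at least $n$ steps with probability at most $(CL^de^{-j^c})^n\le e^{-n}$. Take $n=\lceil t^\beta\ln t\rceil$. Outside a negligible event, $a$ differs from a good configuration on $m\lesssim t^\beta$ edges, and Lemma 3 applies.

That lemma gives $\sum a|\nabla v|\lesssim V$. By the coarea formula and (9), some level $0<s<t^{1-q^2/2}$ satisfies
$$|\partial_a\{|v|>s\}|\lesssim t^{\beta-q^2/2}.$$
Put $R=\lceil\ln t\rceil$, and let $S\subset\mathbb Z^d$ be the open cluster of $0$ within $B_R\cup\{|v|>s\}$. The latter set projects to fewer than $t^3$ vertices of the torus, so $S$ cannot wind around the torus and lies in $B_{t^3}$. Thus Proposition 4 applies to $S$, with $c_0=q^2/4$, and provides a set $F$. At the outer endpoint of each edge of $\partial_aS$,
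$$|u-u'|\le H+s=o(t).\tag{10}$$

**Step 2: following the current.** We use the standard path decomposition of a flow [12]. Write $b=\{x_-,x_+\}$, with $u(x_+)-u(x_-)\ge t$. Run a random path from $x_+$ along open edges on which $u$ increases, choosing each step in proportion to its current. Stop at the first vertex $z_+\notin S$. Define a decreasing path from $x_-$ to $z_-$ in the same way.

Together with $b$, these form a path from $z_-$ to $z_+$. Let $\theta$ be $t$ times its expected unit flow, and let $\mathcal E=\sum\theta^2$. Induction along the values of $u$ shows that an edge is used with probability at most $|a\nabla u|/t$. Hence $\theta^2\le\theta\nabla u$ on every edge.

Write $\langle\cdot\rangle$ for the average over paths, and let $\mathcal D=t\langle|z_+-z_-|_1\rangle$. By (5) and (10),
$$\mathcal E\le t\langle u(z_+)-u(z_-)\rangle\le t\langle(z_+-z_-)_1\rangle+j^{-1/2}\mathcal D+o(t^2).\tag{11}$$

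The increasing paths lie in $\{u\ge u(x_+)\}$ and the decreasing paths in $\{u\le u(x_-)\}$, so they use disjoint edges. Remove $b$ and reverse the part from $z_-$ to $x_-$. The resulting flow has sources of strength $t$ at both $x_+$ and $x_-$, and no other divergence in $B_R$.

By Thomson's principle, its energy on the edges touching $B_R$ is at least $t^2\sum_{x,y\in b}G_R(x,y)$. Here $G_R$ is the Dirichlet Green function of $B_R$, which tends to $G$. Restoring $b$, we obtain
$$\sum_{\text{edges touching }B_R}\theta^2\ge(\rho-o(1))t^2.\tag{12}$$

**Step 3: dissipation in the cells.** Call a cell *overconducting* if its least energy with boundary values $x_1$ exceeds $\sigma'l^d$. Subdivide the cell into cubes of a fixed large side. Then (F4) and Hoeffding's inequality bound the probability of this event by $Ce^{-cl^d}$. Outside a negligible event, $B_{2t^3}$ therefore contains at most $t^\beta$ overconducting cells.

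Call a cell in this ball *exceptional* if it is overconducting, meets $B_{R+1}$, or contains an endpoint of an edge of $\partial_aS$. There are $O(t^\beta)$ such cells, so by Cauchy–Schwarz
$$\sum_{\text{exceptional cells}}|\theta|\le t^{1-c}\mathcal E^{1/2}.\tag{13}$$
Let $U'$ be the union of the other cells of $U(S)$, and let $\mathcal E'$ be the energy of $\theta$ there. The flow is supported in $U'$ and the exceptional cells. By (12),
$$\mathcal E\ge\mathcal E'+(\rho-o(1))t^2.\tag{14}$$

In a cell $Q$ of $U'$, the flow is divergence free. Its pairing with $\nabla x_1$ thus equals its pairing with the gradient of the energy minimizer, and so
$$\Big(\sum_Q\theta_1\Big)^2\le\sigma'l^d\sum_Q\theta^2.\tag{15}$$

**Step 4: slicing.** Fix a coordinate $i$. Let $A(y)$ and $A_F(y)$ be the areas of the sections of $U'$ and $U'\cap F$ by $\{x_i=y\}$. By convexity and reflection symmetry, deleting the $i$th component of a vector does not increase $\tau$. The slicing formula for perimeter and the definition of $w$ then give
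$$w\int A_F^q\,dy\le\mathrm{Per}(F)\le\alpha t^\beta.\tag{16}$$

Suppose that $f\le\min(t,f_1+f_2)$, that $\int|f_2|\le t^{1-c}\mathcal E^{1/2}$, and that $B:=\int f_1^2/A\le C\mathcal E$, with $0/0=0$. We claim that for each $M>0$,
$$\int f\le\frac BM+\frac{q^q}{\beta^\beta}\,\frac{M^q\alpha}{w}\,t^2+Ct^{1-c}\mathcal E^{1/2}.\tag{17}$$

Replacing $f_1$ by $f_1A_F/A$ changes it by at most $(B|U'\setminus F|)^{1/2}$ in $L^1$. Up to the last term of (17), we may therefore replace $f$ by $g=\min(t,(f_1)_+A_F/A)$. This function satisfies $\int g^2/A_F\le B$. Since $\max_{x>0}(x-1)x^{-\beta}=q^q/\beta^\beta$, the substitution $x=MA_F/g$ gives
$$g-\frac{g^2}{MA_F}\le\frac{q^q}{\beta^\beta}\,t^{1-q}(MA_F)^q.$$
Integrating and using (16) proves the claim.

We apply (17) twice, with functions that are constant on each layer of cells.

First, let $f$ be $t$ times the probability that a plane $x_i\in\mathbb Z+\frac12$ separates $z_-$ from $z_+$, averaged over the planes in the layer. Let $f_1$ and $f_2$ be $l^{-1}\sum|\theta_i|$, summed over the cells of the layer that lie in $U'$ or are exceptional, respectively. Then $B\le\mathcal E$, and (13) bounds $f_2$. Taking $M=4d$ and summing over $i$ yields
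$$\mathcal D\le\mathcal E/4+Ct^2+Ct^{1-c}\mathcal E^{1/2}.$$
Together with (11), this shows that $\mathcal E$ and $\mathcal D$ are $O(t^2)$.

Second, take $i=1$ and $f=l^{-1}\sum_{\text{layer}}\theta_1$, split in the same way. A path has net crossing number at most one through a plane, so $f\le t$. By (15), $B\le\sigma'\mathcal E'$. With $M=\sigma'$, inequalities (11) and (17) give
$$\mathcal E\le\mathcal E'+\frac{q^q}{\beta^\beta}\,\frac{(\sigma')^q\alpha}{w}\,t^2+o(t^2).$$
By the choice of $\alpha$, this contradicts (14). Letting $\sigma'\downarrow\sigma$ and $\alpha\uparrow\kappa$, we conclude that for every orientation of $b$,
$$\mathbb P(|I(b)|\ge t)\le\exp\{-(\kappa-o(1))t^\beta\}.\tag{18}$$

### 3.5. Lower Bound from an Insulated Tube

Fix $\eta>0$. By Wulff's theorem and approximation, there is an open convex polytope $P\subset e_1^\perp$ that contains $0$, has unit volume, and has weighted perimeter at most $(1+\eta)w$. Put
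$$h=\Big\lfloor\frac{\beta\rho t}2\Big\rfloor,\qquad A=\frac{\beta t}{q\sigma},\qquad r=\Big\lfloor\frac{t^{1/(d-1)}}{\ln t}\Big\rfloor,\qquad T=\{|x_1-\tfrac12|<h\}\times A^{1/(d-1)}P.$$
For $i\in\{-1,0,1\}$, let $\Pi_i$ be the plane $x_1=\frac12+ih$. Let $D_i$ be the cube of side $2r$ centered where $\Pi_i$ meets the $x_1$-axis. Let $b_0=(0,e_1)$.

Cover all but a fraction $o(1)$ of the lateral faces of $T$ by the mid-sections of disjoint cubes of side $\lceil\ln t\rceil$, called *blocks*. Keep the blocks at distance $C\ln t$ from $\Pi_0$ and from the boundaries of the faces. We impose three conditions.

1. Each block $D$ satisfies $\mathrm{Sep}(D)$. All edges within distance $2$ of the uncovered part of the lateral faces, or of the rim of a mid-section, are closed.
2. All edges crossing a plane $\Pi_i$ in $\overline T$ are closed, except for $b_0$ and two *windows*. The windows consist of the edges crossing $\Pi_{\pm1}$ within distance $r/2$ of the axis.
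3. All other edges in the three cubes $D_i$ are open.

Apart from the events $\mathrm{Sep}(D)$, only $o(t^\beta)$ edges are prescribed. Here $r^d=o(t^\beta)$ because $d\ge3$. By Harris's inequality and (F5), the conditions hold with probability at least
$$\exp\{-(1+\eta+o(1))\,2hwA^q\}=\exp\{-(1+\eta+o(1))\kappa t^\beta\}.\tag{19}$$

The conditions involve a fixed set of $O(t^\beta\ln t)$ edges. Resample these edges to obtain $a'$. Then $a'$ is independent of the conditions and is good with probability tending to one. We show that on these events $I_L(b_0)=t+o(t)$.

**The tube is insulated.** Let $T'$ agree with $T\cap\mathbb Z^d$ outside the blocks. Within a block, let it consist of the vertices joined in that block to the inner half of its boundary. By $\mathrm{Sep}$, the sets $T'$ and $T$ agree on block boundaries. So the only open edges leaving $T'$ are the windows, whose outer endpoints we denote by $Z_\pm$. The only open edge of $T'$ crossing $\Pi_0$ is $b_0$.

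**An averaging rule.** Let $f$ have $a$-energy $\mathcal E_f$, and let tildes refer to $a'$. Consider cubes with side between $r/10$ and $r$. On a fully open cube, Poincaré's inequality puts $f$ within
$$\lesssim r^{1-d/2}\mathcal E_f^{1/2}\tag{20}$$
of a constant, in root mean square. By (1), the same holds for $\tilde f$ on a cube in whose $4j$-neighborhood $a\ge a'$. Since $f=\tilde f$ at large vertices, the constants of two such cubes sharing a cube of side $r/100$ agree up to (20). This remains true along chains of $O(\ln t)$ cubes.

**Potential at the windows.** Apply Lemma 3, normalized by $u'(0)=0$. Take a cube of side $L/4$, centered on the axis, whose near face is at distance $r/4$ beyond $\Pi_1$. Near this cube $a\ge a'$, and $\tilde v$ vanishes on most of it. By (1) and Sobolev's inequality, its $\ell^{2d/(d-2)}$ norm there is $\lesssim V^{1/2}$.

By Hölder's inequality and the averaging rule, chained through the window, the root mean square of $v$ on $D_1$ is
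$$\lesssim r^{1-d/2}V^{1/2}\lesssim t^{1-q^2/2}.$$
With (5), this shows that $|u-h|$ has mean $o(t)$ on $D_1$.

Let $\bar x$ be the reflection of $x$ in $\Pi_1$. The function $|u(x)-h|+|u(\bar x)-h|$ is subharmonic for the network in $D_1$, and its gradient vanishes on the closed edges there. It is therefore subharmonic for the full lattice. The mean value inequality, and the same argument at $\Pi_{-1}$, give
$$u=\pm h+o(t)\quad\text{uniformly on }Z_\pm.\tag{21}$$

**Resistance of the constriction.** Let $g$ be harmonic on $T'$ with $g=\pm1$ on $Z_\pm$, and zero on components that do not reach the windows. Let $i_0=g(e_1)-g(0)$. This is the current through every cross-section. We have $|g|\le1$, and the energy of $g$ is $2i_0\le4$. So the error (20) is $o(1)$ for $g$.

Let $c_+$ and $c_-$ be the means of $g$ on the right and left halves of $D_0$. Reflect $g$ evenly from the right half, and add $i_0(G(x)+G(x-e_1))$. The result is harmonic for the full lattice in $D_0$. The mean value inequality gives
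$$g(e_1)+i_0(G(0)+G(e_1))=c_++o(1).$$
Combining this with the corresponding identity on the left, we get
$$c_+-c_-=\rho i_0+o(1).\tag{22}$$

**Resistance of the tube.** Let $\Sigma$ be the set of lattice points of $A^{1/(d-1)}P$ at distance at least $2K$ from its boundary, so that $|\Sigma|=(1+o(1))A$. By the averaging rule, $|\tilde g-c_+|$ has mean $o(1)$ on $[2r,4r]\times\Sigma$. The points within distance $r$ of the wall form a fraction $o(1)$, and there we use $|g|\le1$.

Similarly $|\tilde g-1|$ has mean $o(1)$ on $[h-3r,h-r]\times\Sigma$. For this, extend $g$ by $1$ to the outer half of $D_1$ and chain through the window. We can thus choose integers $y_-\in[2r,3r]$ and $y_+\in[h-3r,h-2r]$ such that, on $\Omega=[y_-,y_+)\times\Sigma$, the sum of $E_1$ for the function $g$ telescopes to
$$\sum_\Omega E_1=A(1-c_+)+o(t).$$

Within distance $K+1$ of $\Omega$ we have $a=a'$, so (2) applies to $g$. Since $|\Omega|=O(t^2)$, Cauchy–Schwarz gives $\sum_\Omega(|J|+\Lambda)=O(t)$. Hence $\sum_\Omega|J-\sigma E|=o(t)$.

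The sum $\sum_\Omega J_1$ weights the longitudinal currents in the right half of $T'$ by numbers in $[0,1]$. All but $o(t^2)$ of these weights equal one. By Cauchy–Schwarz again, $\sum_\Omega J_1=hi_0+o(t)$. Treating the left half in the same way, we obtain
$$hi_0=\sigma A(1-c_+)+o(t),\qquad hi_0=\sigma A(1+c_-)+o(t).$$
Add these and use (22), noting that $2h/(\sigma A)\to q\rho$. This gives $i_0=2/(\beta\rho)+o(1)$.

In particular $b_0$ is connected to the windows. By (21) and the maximum principle, $u=hg+o(t)$ on its component in $T'$. Therefore $I_L(b_0)=hi_0+o(t)=t+o(t)$. Since $\eta$ is arbitrary, (19) yields
$$\mathbb P(|I(b_0)|\ge t)\ge\exp\{-(\kappa+o(1))t^\beta\}.\tag{23}$$
Together with (18), this proves Theorem 1. ∎

### 3.6. The Limiting Distribution and Scaling of the Largest Current

*Proof of Theorem 2.* (a) Let $u$ be the plate potential. Define $\phi$ as $\ell_{e_1}$ on $\mathcal C_\infty$ and as a constant on each finite cluster, and then reset $\phi$ to the prescribed values on the plates. By (F1) and (F3), with probability tending to one the constants can be chosen so that $|\phi-x_1|\le(\ln L)^C$ in the cube.

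Then $a\nabla\phi=I$ except on the edges touching the plates. By the ergodic theorem and (F4), both $\phi$ and $u$ have energy $(\sigma+o(1))L^d$. Since $u$ minimizes the energy,
$$\sum a|\nabla(u-\phi)|^2=o(L^d).\tag{24}$$
The ergodic theorem for $I$ now gives (a).

(b) Let $t_L=(d\ln L/\kappa)^{1/\beta}$ and fix $\varepsilon\in(0,1)$. By (18), Lemma 2(b) and a union bound, no periodic current exceeds $(1+\varepsilon)t_L$, with probability tending to one.

For the lower bound, choose $L^{d-o(1)}$ disjoint cubes of side $(\ln L)^C$, each centered at an edge parallel to $e_1$, and periodize each of them. For large $C$, Lemma 2(b) at both sizes shows that, with probability tending to one, all the resulting central currents are within $2$ of the true ones. These central currents are independent. By (23), each exceeds $(1-\varepsilon)t_L$ with probability at least $L^{-d(1-\varepsilon)^\beta-o(1)}$. So at least one does, with probability tending to one. The same argument applies to $I$ in the central cube.

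It remains to compare $I$ with the plate current. With probability tending to one, the event in the proof of Lemma 1 holds at every $x$ in the central cube, with $j$ a small power of $L$. By (24) and the gradient bound in (F2), the quantities $J(x)$ and $\Lambda(x)$ for $u-\phi$ are uniformly $o(1)$. By (4), so is $\xi$. Then (3) gives
$$|a\nabla(u-\phi)(x)|\le o(1)\big(1+\max_i|a\nabla\ell_{e_i}(x)|\big).$$
The right side is uniformly $o(t_L)$, by (18) and lattice symmetry. ∎

## 4. Conclusion

At every fixed $p\in(p_c,1)$, the large current tail in three dimensions is $\exp\{-(\kappa+o(1))t^{3/2}\}$, and the largest bulk current is asymptotic to $(3\ln L/\kappa)^{2/3}$. The rate combines three quantities: the least resistance $\rho$ of a one-bond constriction, the conductivity $\sigma$ of the material that feeds it, and the cost $w$ of insulating that material. The last comes from the surface tension that also governs large finite clusters [5]. This gives a precise form to the link between large currents and cluster statistics that was suggested in [18].

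The theorems take $t\to\infty$ at fixed $p$. They do not exclude an approximately exponential range of moderate currents near threshold, where the simulations of [18] were made. Dimension two and the extreme currents near the sample boundary are also not treated here.

## Appendix. The cost of insulating walls

We first prove a local estimate, following the interface arguments of Cerf [5] and Bodineau [3].

For $W\subset(0,1)^d$, let $\mathcal A_n(W,\delta)$ be the following event for the configuration in $[0,n)^d$. There is a union $S'$ of its clusters such that the set of $y\in[0,n)^d$ satisfying both

- $\lfloor y\rfloor$ lies in a cluster of diameter at least $\sqrt n$, and
- $\mathbf 1_{S'}(\lfloor y\rfloor)\ne\mathbf 1_W(y/n)$

has volume at most $\delta n^d$. Write $\mathrm{Per}_0(W)=\mathrm{Per}(W;(0,1)^d)$.

**Lemma 5.** *If $\mathrm{Per}_0(W)<\infty$ and $\varepsilon>0$, there is $\delta>0$ such that for large $n$,*
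$$\mathbb P(\mathcal A_n(W,\delta))\le\exp\{-(\mathrm{Per}_0(W)-\varepsilon)n^{d-1}\}.$$

*Proof.* Fix a small $\vartheta>0$. De Giorgi's structure theorem and Vitali's covering theorem give finitely many disjoint closed cubes $Q_i\subset(0,1)^d$, with sides $r_i$ and mid-plane normals $\nu_i$, such that:

- in $Q_i$, the set $W$ differs from one half of the cube by volume at most $\vartheta r_i^d$;
- $|\sum_i\tau(\nu_i)r_i^{d-1}-\mathrm{Per}_0(W)|\le\vartheta$.

Take $\delta=\vartheta\min_ir_i^d$, and suppose that $\mathcal A_n(W,\delta)$ holds. Call a vertex of $nQ_i$ *wrong* if its cluster has diameter at least $\sqrt n$ and it lies in exactly one of $S'$ and the chosen half. There are at most $3\vartheta(nr_i)^d$ wrong vertices. By averaging, some concentric cube $Q_i'$, of integer side between $(1-\sqrt\vartheta)nr_i$ and $nr_i$, has at most $C\sqrt\vartheta(nr_i)^{d-1}$ wrong boundary vertices.

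Close all edges at these vertices, and at the $O(n^{d-3/2})$ boundary vertices within distance $C\sqrt n$ of the mid-plane. Then $\mathrm{Sep}(Q_i')$ holds. Indeed, a surviving path between the halves would have diameter at least $\sqrt n$, and neither of its endpoints would be wrong. Exactly one endpoint would then lie in $S'$, which is impossible for a union of clusters.

The choice of the cubes and of the modified vertices, together with the change in probability, costs a factor at most $\exp\{(\varepsilon_\vartheta+o(1))n^{d-1}\}$, where $\varepsilon_\vartheta\to0$ as $\vartheta\to0$. The events $\mathrm{Sep}(Q_i')$ are independent, so (F5) completes the proof. ∎

*Proof of Proposition 4.* Closing the edges of $\partial_aS$ costs a factor at most $(Ct^{3d})^{t^{\beta-c_0}}=e^{o(t^\beta)}$. We may therefore take $S$ to be the cluster of the origin. We may also assume that its diameter is at least $l$, since otherwise $F=U(S)$ works.

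Call a cell regular if its corner $z$ is $l$-regular. By (F1) and finite range dependence, outside a negligible event at most $t^\beta$ cells in $B_{2t^3}$ are irregular. If a regular cell meets $S$, so do all its neighbors. Hence $U=U(S)$ satisfies $\mathrm{Per}(U)\le Cl^{d-1}t^\beta$. Define
$$\Phi(n)=\inf_F\{\mathrm{Per}(F)+n^{-1}|F\triangle U|\},\qquad n_*=t^{(1-q)/2}.$$
It suffices to bound the probability that $\Phi(n_*)\ge\alpha t^\beta$. Assume this inequality.

*Choice of scale.* Let $\lambda=\lceil\ln t\rceil$. On $[1,n_*]$, the function $\Phi$ is nonincreasing and varies by a factor of at most $Cl^{d-1}$. The interval $[\sqrt{n_*},n_*]$ contains at least $c\ln t/\ln\ln t$ powers of $\lambda$. One of them, $n$, must therefore satisfy $\Phi(n/\lambda)\le2\Phi(n)$.

Put $N=\Phi(n)\ge\alpha t^\beta$, and choose $F$ with
$$\mathrm{Per}(F)\le3N,\qquad |F\triangle U|\le3Nn/\lambda.$$
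Intersecting with a convex set does not increase the perimeter, so we may assume $F\subset[-2t^3,2t^3]^d$.

*Localization.* Fix a small $\eta>0$, and let $Q_x=x+(0,n)^d$ for $x\in\mathbb Z^d$. Choose a Lipschitz partition of unity $\psi_x\ge0$, compactly supported in the $Q_x$, with
$$\psi_x\le(1+\eta)n^{-d},\qquad \tau(\nabla\psi_x)+\psi_x/n\le Mn^{-d-1},$$
where $M=M(\eta)$. To construct it, rescale a smooth probability density on $(0,1)^d$ that is compactly supported and bounded by $1+\eta$, and convolve with the indicator of a unit cube. Define
$$Y(Q)=\inf_Z\{\mathrm{Per}(Z;Q)+Mn^{-1}|(Z\triangle F)\cap Q|\}.$$

For near-minimizers $Z_x$ in the cubes $Q_x$, let $f=\sum\psi_x\mathbf 1_{Z_x}$. Since $\sum\nabla\psi_x=0$,
$$\nabla f=\sum\psi_x\nabla\mathbf 1_{Z_x}+\sum(\mathbf 1_{Z_x}-\mathbf 1_F)\nabla\psi_x.$$
Use the level sets of $f$ as competitors for $\Phi(n)$. The coarea formula gives
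$$N\le(1+\eta)n^{-d}\sum_xY(Q_x)+3N/\lambda.$$
The cubes $Q_x$ form $n^d$ grids of disjoint cubes. Hence one grid has $\sum Y(Q)\ge(1-2\eta)N$.

*Discarding cubes.* The choices $Z=\emptyset$ and $Z=Q$, with the relative isoperimetric inequality, give
$$Y(Q)\le M\min\{n^{d-1},\,Cn^{-1}\mathrm{Per}(F;Q)^{d/(d-1)}\}.$$
So the cubes with $\mathrm{Per}(F;Q)\notin[\zeta n^{d-1},\zeta^{-1}n^{d-1}]$ contribute at most $CM(\zeta^{1/(d-1)}+\zeta)N$. Fix $\zeta$ so that this is at most $\eta N$, and discard them.

Also discard each cube in which $F\triangle U$ and the irregular cells of $U$ together fill more than a fraction $\lambda^{-1/2}$. These cubes contribute at most
$$M\lambda^{1/2}\big(3N/\lambda+t^\beta l^d/n\big)=o(N).$$
At most $3N/(\zeta n^{d-1})$ cubes remain, and they satisfy $\sum Y(Q)\ge(1-4\eta)N$.

*Counting.* The family $\{W:\mathrm{Per}_0(W)\le1/\zeta\}$ is compact in $L^1$. Apply Lemma 5 to each member with $\varepsilon=\eta\zeta$, taking $\delta(W)\le\varepsilon/M$. Choose a finite cover of the family by balls with centers $W$ and radii $\delta(W)/2$.

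Label each remaining cube $Q$ by a center $W_Q$ whose ball contains the rescaled set $F\cap Q$. Then $Y(Q)\le(\mathrm{Per}_0(W_Q)+\varepsilon)n^{d-1}$, and therefore
$$\sum_Q(\mathrm{Per}_0(W_Q)-\varepsilon)n^{d-1}\ge(1-10\eta)\alpha t^\beta.\tag{25}$$

Consider a vertex outside the irregular cells of $U$ whose cluster has diameter at least $\sqrt n\ge l$. By regularity, it lies in $S$ exactly when it lies in $U$. So for large $t$, the translate of $\mathcal A_n(W_Q,\delta(W_Q))$ occurs in each remaining cube, with $S'$ the part of $S$ in that cube.

For a fixed scale and a fixed labeled family of cubes of one grid, these events are independent. By Lemma 5 and (25), they occur together with probability at most $\exp\{-(1-10\eta)\alpha t^\beta\}$. The family has at most $Cl^{d-1}t^\beta/n^{d-1}\le t^{\beta-c}$ cubes, each with $O(t^{3d})$ choices of position and label. The total number of choices, including the scale and the grid, is thus $e^{o(t^\beta)}$. A union bound, followed by $\eta\to0$, completes the proof. ∎

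## References

1. P. Antal and A. Pisztora. On the chemical distance for supercritical Bernoulli percolation. *Ann. Probab.* 24, 1996.
2. S. Armstrong and P. Dario. Elliptic regularity and quantitative homogenization on percolation clusters. *Comm. Pure Appl. Math.* 71, 2018. arXiv:1609.09431.
3. T. Bodineau. The Wulff construction in three and more dimensions. *Comm. Math. Phys.* 207, 1999.
4. A. Bou-Rabee, W. Cooperman and P. Dario. Rigidity of harmonic functions on the supercritical percolation cluster. arXiv:2303.04736.
5. R. Cerf. *The Wulff Crystal in Ising and Percolation Models.* Lecture Notes in Mathematics 1878, Springer, 2006.
6. S.-K. Chan, J. Machta and R. A. Guyer. Large currents in random resistor networks. *Phys. Rev. B* 39:9236, 1989.
7. P. Dario. Optimal corrector estimates on percolation clusters. *Ann. Appl. Probab.* 31, 2021. arXiv:1805.00902.
8. P. M. Duxbury, P. L. Leath and P. D. Beale. Breakdown properties of quenched random systems: The random-fuse network. *Phys. Rev. B* 36:367, 1987.
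9. A. Faggionato. Scaling limit of the directional conductivity of random resistor networks on simple point processes. arXiv:2108.11258.
10. C. Gu. An efficient algorithm for solving elliptic problems on percolation clusters. *Ann. Appl. Probab.* 32, 2022. arXiv:1907.13571.
11. Y. S. Li and P. M. Duxbury. Size and location of the largest current in a random resistor network. *Phys. Rev. B* 36:5411, 1987.
12. R. Lyons and Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.
13. J. Machta and R. A. Guyer. Largest current in a random resistor network. *Phys. Rev. B* 36:2142, 1987.
14. F. Maggi. *Sets of Finite Perimeter and Geometric Variational Problems.* Cambridge University Press, 2012.
15. R. A. Moser and G. Tardos. A constructive proof of the general Lovász local lemma. *J. ACM* 57, 2010.
16. M. D. Penrose and A. Pisztora. Large deviations for discrete and continuous percolation. *Adv. Appl. Probab.* 28, 1996.
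17. S. Redner. Fractal and multifractal scaling of electrical conduction in random resistor networks. arXiv:0710.1105.
18. F. Shi, S. Wang, M. G. Forest and P. J. Mucha. Percolation-induced exponential scaling in the large current tails of random resistor networks. arXiv:1209.2483.
19. G. Stampacchia. Le problème de Dirichlet pour les équations elliptiques du second ordre à coefficients discontinus. *Ann. Inst. Fourier* 15, 1965.
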